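\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Stably irrational hypersurfaces with trivial Chow groups]{Stably irrational hypersurfaces with a decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth hypersurfaces over $\Q$, of degree $12$ and of any dimension $N\geq 107$, which over $\C$ admit an integral decomposition of the diagonal but are not retract rational, and hence not stably rational.
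In large dimensions one can arrange that, over every field containing $\C$, all integral Chow groups up to a prescribed dimension are generated by linear subspaces.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety $X$ over an algebraically closed field $k$ which is stably rational, or merely retract rational, satisfies $\CH_0(X_L)\simeq \Z$ for every field extension $L/k$.
This condition is equivalent to the existence of an integral decomposition of the diagonal, see \cite[Lemma 1.3]{ACP}.
Since the work of Voisin \cite{Vo1} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}, it has been the main tool in the stable rationality problem for hypersurfaces.

Totaro \cite{To} showed that a very general complex hypersurface of dimension $N\geq 3$ has no such decomposition if its degree is at least about $2N/3$.
Schreieder \cite{Sch} lowered the bound to $\log_2N+2$.
Recently, Hotchkiss \cite{Ho} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ} settled all degrees $d\geq 5$ and $d=4$, respectively.
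Among cubics, the case of threefolds is due to Engel--de Gaay Fortman--Schreieder \cite{EGFS}.

Special hypersurfaces behave differently.
Many smooth cubics have a decomposition of the diagonal \cite{Vo2,CT}, and so do Fermat hypersurfaces of prime degree and large dimension, by Fiammengo--L\"uders \cite[Theorem 1.7]{FL}.
Tschinkel--Zhang \cite{TZ} found stably rational smooth cubics in all dimensions $N\geq 3$.
One may therefore ask whether, for smooth hypersurfaces, the decomposition of the diagonal is the only obstruction to stable rationality.

For arbitrary rationally connected varieties, this was a well-known question.
It has just been answered in the negative by Fiammengo--L\"uders \cite[Theorems 1.3 and 1.6]{FL} and, as they report, independently by Ottem; see also \cite{RR}.
The examples in \cite{FL} are a conic bundle over $\CP^3$ and a sevenfold constructed for that purpose.
To my knowledge, the literature contains no smooth hypersurface which has a decomposition of the diagonal and is known to be stably irrational.

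\subsection{Main result}
We show that such hypersurfaces exist, in fixed degree and in all large dimensions.
Moreover, stable rationality does not follow even if one imposes the analogous condition on cycles of any bounded dimension.

\begin{theorem}\label{thm:main}
Let $d\geq 12$ be divisible by $6$ and let $c\geq 0$.
Let $k$ be a field in which $d(d-1)$ is invertible and which is not algebraic over a finite field.
For every
$$
N\geq d(c+2)(c+29)/6
$$
there is a smooth hypersurface $X\subset \CP^{N+1}_k$ of degree $d$ with the following properties.
\begin{enumerate}
\item For every field extension $L/\overline k$ and all $0\leq i\leq c$, the group $\CH_i(X_L)$ is isomorphic to $\Z$, generated by a linear subspace.
In particular, $X_{\overline k}$ admits an integral decomposition of the diagonal.
\item The variety $X_{\overline k}$ is not retract rational, and hence not stably rational.
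\end{enumerate}
\end{theorem}

For $c=0$, the theorem applies in all dimensions $N\geq 10d$.
By Merkurjev's theorem \cite[Theorem 2.11]{Me}, all unramified elements of $X_{\overline k}$ with values in any cycle module are constant.
So the irrationality of these examples cannot be seen by unramified cohomology, nor by any degeneration argument which obstructs the decomposition of the diagonal.

The main open problem in this area is whether very general cubics of dimension at least four are stably irrational.
This paper does not solve it; our construction needs $d\geq 12$.

\subsection{Explicit equations}\label{subsec:equations}
We write down the examples for $d=12$ and $c=0$.
Any integer $N\geq 107$ has the form $N=3m+s+21$ with $m\geq 22$ and $s\in\{20,21,22\}$.
Take homogeneous coordinates
$$
x_0,\quad t_i,u_i,w_i\ \ (1\leq i\leq m),\quad y_1,\dots,y_{22},\quad z_1,\dots,z_s
$$
on $\CP^{N+1}$, and consider the quadrics
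\begin{align}\label{eq:g}
g_{2i-1}:=x_0u_i-t_i^2,\qquad g_{2i}:=x_0w_i+w_i^2-t_iu_i\qquad (1\leq i\leq m).
\end{align}
Let $M_1=x_0^2$, and let $M_2,\dots,M_{2m+s}$ be distinct monomials of the form $x_0t_i$ or $t_it_j$ with $i<j$.
Then the polynomial
\begin{align*}
\sum_{i=1}^{22}t_iy_i^{11}
&+7\Big(\sum_{\nu=1}^{2m}M_\nu g_\nu^2+\sum_{j=1}^sM_{2m+j}z_j^4\Big)^2\\
&-5\Big(x_0^{12}+\sum_{i=1}^m(t_i^{12}+u_i^{12}+w_i^{12})+\sum_{j=1}^sz_j^{12}\Big)
\end{align*}
defines a smooth complex hypersurface which has an integral decomposition of the diagonal and is not retract rational.

\subsection{Unirational hypersurfaces}
The proof also bounds from below the dimension of any variety stably birational to $X$.
Combined with the unirationality theorem of Harris--Mazur--Pandharipande \cite{HMP}, this gives the following.

\begin{corollary}\label{cor:unirational}
For every sufficiently large $N$, there is a smooth complex hypersurface of degree $12$ and dimension $N$ which is unirational and has an integral decomposition of the diagonal, but is not stably birational to any variety of dimension less than $N/5$.
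\end{corollary}

\subsection{Method}
The Chow groups are computed one prime at a time.
The variables $y_i$ enter the equation only through their $(d-1)$-st powers, and this removes all primes that do not divide $d-1$.
The variables $z_j$ enter only through their $(d/3)$-th powers, and this removes all primes that do not divide $d$.
In both cases we split the Chow groups into eigenspaces and show that each eigenspace comes from a simple quotient.
This idea is due to Inose--Mizukami \cite{IM}, and it is applied to decompositions of the diagonal in \cite{FL}.
The quotients are treated by the method of Roitman \cite{Ro} and Esnault--Levine--Viehweg \cite{ELV}, which uses linear subspaces.

To disprove retract rationality, we specialize $R$-equivalence, as in \cite{Ko,FL}.
Our special fibre maps to a product of elliptic curves, so its rational curves lie in the fibres of that map.
We then show that the rational points on such curves cannot reach the boundary of a fibre.
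Following Schreieder \cite{Sch}, we use a diagonal quadratic form with monomial coefficients to control many variables in small degree.
As in \cite{Ho,BBPZ}, some variables of this form stand for nonlinear equations.

The difficulty is to reconcile the two halves.
The usual way to keep points away from the boundary is to make the boundary an anisotropic quadric.
Here the terms $t_iy_i^{d-1}$ have odd degree in $y_i$, and so the boundary does have rational points.
We get around this by letting the whole quadratic form enter through a single square $T^2$.
The fibres then map to a variety of the form
$$
\tau_1Y_1^{d-1}+\dots+\tau_rY_r^{d-1}+T^2=h .
$$
A rational curve which runs from a point with $Y=0$ to infinity must cross a valuation at which some $\tau_iY_i^{d-1}$ first becomes a unit.
We show that this happens for only one $i$ at a time.
At that valuation the equation reduces to the hyperelliptic curve $Y^{d-1}+T^2=1$, which a rational curve cannot dominate.
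This is Lemma \ref{lem:key}, the main new ingredient.

\section{Preliminaries}

\subsection{Conventions}
Varieties are integral, separated and of finite type over a field.
For a prime $\ell$, we write $\CH_i(U)_{(\ell)}:=\CH_i(U)\otimes\Z_{(\ell)}$.
Our reference for Chow groups is \cite{Fu}.

\subsection{Retracts}\label{subsec:retracts}
A variety $X$ is a \emph{retract} of a variety $Z$ if there are dense open subsets $V\subset X$ and $W\subset Z$, and morphisms $\iota:V\to W$ and $\rho:W\to V$, with $\rho\circ\iota=\id_V$.
One may replace $V$ by any dense open subset and $W$ by its preimage.
The variety $X$ is retract rational if it is a retract of an affine space.

If $X$ and $Y$ are stably birational over an algebraically closed field, then $X$ is a retract of $Y\times\A^b$ for some $b$.
Indeed, $Y\times \A^b$ is birational to some $X\times\A^a$, and one takes the projection to $X$ together with a general constant section.

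\subsection{$R$-equivalence}
Let $X$ be a proper scheme over a field $L$.
Then $R$-equivalence is the equivalence relation on $X(L)$ generated by $\varphi(0)\sim\varphi(1)$ for all $L$-morphisms $\varphi:\CP^1_L\to X$.
We use the following standard fact, see \cite{Ko} or \cite[Lemma 2.8]{FL}.

\begin{lemma}\label{lem:R}
Let $\mathcal X$ be a proper scheme over a discrete valuation ring with fraction field $L$ and residue field $F$.
Then the reduction map $\mathcal X(L)\to\mathcal X(F)$ sends $R$-equivalent points to $R$-equivalent points.
\end{lemma}

\subsection{Chow groups of fibres}

\begin{lemma}\label{lem:fibres}
Let $U\to B$ be a morphism of schemes of finite type over a field.
Let $H$ be a finite group of order prime to $\ell$ which acts on $U$ over $B$.
If $\CH_i(U_b)_{(\ell)}^H=0$ for all $i\leq c$ and all scheme points $b\in B$, then $\CH_i(U)_{(\ell)}^H=0$ for all $i\leq c$.
\end{lemma}

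\begin{proof}
Taking $H$-invariants is exact on $\Z_{(\ell)}[H]$-modules.
We argue by noetherian induction on $B$, and may assume that $B$ is integral, with generic point $\eta$.
The claim then follows from the localization sequence
$$
\varinjlim_{B'\subsetneq B}\CH_i(U\times_BB')\to\CH_i(U)\to\CH_{i-\dim B}(U_\eta)\to 0,
$$
where $B'$ runs through the proper closed subsets of $B$.
\end{proof}

\section{Degeneration method}

Let $U$ be a scheme of finite type over a field $F$.
We call a subset $\Omega\subset U(F)$ \emph{saturated} if the following holds.
Whenever a rational map $\CP^1_F\dashrightarrow U$ over $F$ is defined at some $F$-point and sends it into $\Omega$, it is defined at all $F$-points and sends all of them into $\Omega$.
The map is allowed to have poles at closed points of higher degree.

\begin{proposition}\label{prop:degeneration}
Let $A$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $\kappa$.
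Let $\mathcal U\subset\A^n_A$ be a closed subscheme whose generic fibre $U$ is geometrically integral.
Suppose that there are a field extension $F/\kappa$, an integer $m\geq 1$ and a saturated subset $\Omega$ of the $F$-points of $\mathcal U\times_AF$ such that
\begin{enumerate}[(a)]
\item $\mathcal U$ is smooth over $A$ at some point of $\Omega$;
\item the coordinates of each point of $\Omega$ generate a field of transcendence degree at least $m$ over $\kappa$.
\end{enumerate}
Then $U_{\overline K}$ is not a retract of $Y\times\A^b$ for any $b\geq 0$ and any $\overline K$-variety $Y$ with $\dim Y<m$.
\end{proposition}

\begin{proof}
Assume the contrary.
A finite extension of $K$ changes neither the special fibre nor the hypotheses.
So we may assume that $Y$, the open subsets $V\subset U$ and $W\subset Y\times\A^b$, and the morphisms $\iota$ and $\rho$ of Section \ref{subsec:retracts} are defined over $K$.

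Let $\mathcal X$ be the closure of $\mathcal U$ in $\CP^n_A$.
It is proper over $A$ and contains $\mathcal U$ as an open subscheme.
Since $\Omega$ is saturated, it is a union of $R$-equivalence classes in $\mathcal X(F)$.

Choose a complete discrete valuation ring $A'$ which dominates $A$ and has residue field $F$, see \cite[Theorem 29.1]{Ma}.
Let $L$ be its fraction field.
Let $P_0\in\Omega$ be a point as in (a).
By Hensel's lemma, \'etale coordinates at $P_0$ identify the set of lifts of $P_0$ to $\mathcal U(A')$ with a product of $\dim U$ copies of the maximal ideal of $A'$.
These lifts are therefore Zariski dense in the variety $U_L$, and we may choose one of them, say $P$, in $V(L)$.

Write $\iota(P)=(y,a)\in Y(L)\times L^b$.
As $K$ is infinite, there is some $a'\in K^b$ with $(y,a')\in W(L)$.
Put $Q:=\rho(y,a')$.
The rational map
$$
\sigma\longmapsto\rho\big(y,a+\sigma(a'-a)\big)
$$
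extends to a morphism $\CP^1_L\to\mathcal X_L$ which joins $P$ to $Q$.
By Lemma \ref{lem:R}, the reduction of $Q$ lies in $\Omega$.
In particular, $Q\in\mathcal U(A')$, and by (b) there are $m$ coordinates of $Q$ whose reductions are algebraically independent over $\kappa$.
These coordinates are then algebraically independent over $K$.
But they lie in the subfield $K(y)\subset L$, which has transcendence degree at most $\dim Y<m$ over $K$.
This is a contradiction.
\end{proof}

\section{A special hypersurface}\label{sec:construction}

Let $d\geq 12$ be divisible by $6$ and let $c\geq 0$.
We put
$$
e:=d/3,\qquad r:=(c+2)(d-1),\qquad s_0:=e(c+2)(c+5)/2 .
$$
Note that $e$ is even.
Fix integers
\begin{align}\label{eq:ms}
m\geq r\qquad\text{and}\qquad s\in\{s_0,s_0+1,s_0+2\},
\end{align}
and put $N:=3m+r+s-1$.
As $m$ and $s$ vary, $N$ takes every integer value $\geq 4r+s_0-1$.
In particular, it takes every value $\geq d(c+2)(c+29)/6$.

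We use homogeneous coordinates $x,y_1,\dots,y_r,z_1,\dots,z_s$ on $\CP^{N+1}$, where $x$ stands for the $3m+1$ coordinates $x_0$ and $t_i,u_i,w_i$ with $1\leq i\leq m$.
Let $g_1,\dots,g_{2m}$ be the quadrics in (\ref{eq:g}).
Let $M_1:=x_0^2$, and choose distinct monomials $M_2,\dots,M_{2m+s}$ of the form $x_0t_i$ or $t_it_j$ with $i<j$.
There are enough such monomials if $s\leq (m-1)(m-2)/2$.
This holds because
$$
s\leq (c+2)^2d\leq (c+2)^2(d-2)^2/2\leq (m-2)^2/2 .
$$
The polynomial
\begin{align}\label{eq:T}
T:=x_0^{d/2-6}\sum_{\nu=1}^{2m}M_\nu g_\nu^2+x_0^{d/6-2}\sum_{j=1}^sM_{2m+j}z_j^e
\end{align}
is homogeneous of degree $d/2$.
We also put
$$
h:=x_0^d+\sum_{i=1}^m(t_i^d+u_i^d+w_i^d).
$$

We work over a field $k_0$ with two elements $\pi$ and $\lambda$, of one of the following types:
\begin{itemize}
\item $k_0=\Q$, and $\pi,\lambda$ are distinct primes which do not divide $d(d-1)$;
\item $k_0=\F_p(\pi)$ is a rational function field with $p\nmid d(d-1)$, and $\lambda=\pi-1$.
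\end{itemize}
For the rest of the paper, $X\subset\CP^{N+1}_{k_0}$ is the hypersurface of degree $d$ given by
\begin{align}\label{eq:X}
\sum_{i=1}^rt_iy_i^{d-1}+\lambda T^2-\pi\Big(h+\sum_{j=1}^sz_j^d\Big)=0 .
\end{align}

\begin{lemma}\label{lem:smooth}
The hypersurface $X$ is smooth, and hence geometrically integral.
\end{lemma}

\begin{proof}
It suffices to check smoothness modulo $\lambda$, where $\pi$, $d$ and $d-1$ are invertible.
There the equation becomes a sum of forms in disjoint sets of variables, and every variable occurs.
These forms are the binary forms $t_iy_i^{d-1}-\pi t_i^d$ for $i\leq r$, and nonzero multiples of $d$-th powers of single variables.
The partial derivatives of each of them vanish simultaneously only at the origin.
\end{proof}

\section{A vanishing result}

In this section we compute the Chow groups of $X$ in dimensions at most $c$.
We begin with an affine variant of an argument from \cite{ELV}, in which we keep track of the denominators.

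\begin{lemma}\label{lem:cubic}
Let $E$ be a field and let $V\subset\A^n_E$ be the zero scheme of a polynomial $f$ of degree at most three.
If $n\geq c+1+\binom{c+3}{2}$, then $\CH_i(V)_{(\ell)}=0$ for all $i\leq c$ and all primes $\ell\geq 5$.
\end{lemma}

\begin{proof}
Fix $0\leq i\leq c$ and let $0\leq j\leq i$.
Consider a projective $E$-variety $B$ of dimension $i-j$ with a morphism to the Grassmannian of $j$-planes in $\CP^n$.
Let $P\subset B\times\CP^n$ be the corresponding $\CP^j$-bundle, and let $P^\circ$ be the preimage of $\A^n$ in $P$.
If $P^\circ$ maps into $V$, then it does so properly, and the pushforward of $[P^\circ]$ is a class in $\CH_i(V)$.
Let $R_j\subset\CH_i(V)_{(\ell)}$ be the submodule generated by all such classes, and put $R_{i+1}:=0$.
We have $R_0=\CH_i(V)_{(\ell)}$, so it suffices to prove $R_j\subset R_{j+1}$.

Take $B$ and $P$ as above, with $P^\circ\neq\emptyset$.
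The generic fibre of $P^\circ\to B$ is an affine $j$-plane $\Pi\subset V_{E(B)}$.
Choose a complement, of dimension $n-j$, to the space of directions of $\Pi$.
For a vector $v$ in this complement and $p\in\Pi$, we have
$$
f(p+v)=f_1(p;v)+f_2(p;v)+f_3(v),
$$
where $f_a$ is homogeneous of degree $a$ in $v$ and has degree at most $3-a$ in $p$.
The condition that $f_1,f_2,f_3$ vanish identically in $p$ thus amounts to $\binom{j+2}{2}$ linear equations, $j+1$ quadratic equations and one cubic equation in $v$.
These are $\binom{j+3}{2}\leq n-j-1$ equations in $\CP^{n-j-1}$.
After adding linear equations if necessary, \cite[Proposition 14.1]{Fu} shows that their zero scheme carries a zero-cycle of degree $3\cdot 2^{j+1}$.
So it has a point over an extension $E'/E(B)$ of degree prime to $\ell$.
Over $E'$, the plane $\Pi$ therefore lies in an affine $(j+1)$-plane $\Pi'\subset V_{E'}$.

Choose a projective variety $B'$ with function field $E'$ such that the induced rational maps to $B$ and to the Grassmannian of $(j+1)$-planes are morphisms.
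Let $P'\to B'$ be the resulting $\CP^{j+1}$-bundle.
It contains $P\times_BB'$, and its affine part $P'^\circ$ maps into $V$.
An affine linear function on $\Pi'$ with zero locus $\Pi$ is a rational function on $P'^\circ$.
Its divisor has the form
$$
[P^\circ\times_BB']+\sum_\Delta n_\Delta[P'^\circ\times_{B'}\Delta],
$$
where $\Delta$ runs through the prime divisors of $B'$.
Push this relation forward to $V$.
The first term gives $[E':E(B)]$ times the class of $P^\circ$, and the other terms lie in $R_{j+1}$.
(For $j=i$ there are no other terms.)
As $[E':E(B)]$ is prime to $\ell$, this proves $R_j\subset R_{j+1}$.
\end{proof}

\begin{lemma}\label{lem:diagonal}
Let $E$ be a field which contains a primitive $n$-th root of unity, and let $\ell$ be a prime which does not divide $n$.
Let $a_j,\alpha,\beta\in E$ be arbitrary, and let $V\subset\A^b_E$ be one of the following schemes:
\begin{enumerate}
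\item $V=\{\sum_j a_jz_j^n=\alpha\}$, where $b\geq n(c+2)$;
\item $V=\{\sum_j a_jz_j^n=\alpha,\ \sum_j z_j^{3n}=\beta\}$, where $b\geq n(c+2)(c+5)/2$ and $\ell\geq5$.
\end{enumerate}
Then $\CH_i(V)_{(\ell)}=0$ for all $i\leq c$.
\end{lemma}

\begin{proof}
Put $q:=c+2$ in case (1) and $q:=(c+2)(c+5)/2$ in case (2), so that $b\geq nq$.
The group $G:=\mu_n^b$ acts on $V$ by scaling the coordinates.
Given disjoint nonempty subsets $I_1,\dots,I_q\subset\{1,\dots,b\}$, let $H\simeq\mu_n^q$ be the subgroup of $G$ whose $a$-th factor multiplies all coordinates in $I_a$ by the same root of unity.
We claim that
\begin{align}\label{eq:invariants}
\CH_i(V)_{(\ell)}^H=0\qquad\text{for all }i\leq c.
\end{align}

Let us first see that this proves the lemma.
After tensoring with $\Z[\zeta_n]$, the module $\CH_i(V)_{(\ell)}$ is the direct sum of its eigenspaces for the characters $\chi=(\chi_1,\dots,\chi_b)\in(\Z/n)^b$ of $G$.
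Any family of $n$ elements of $\Z/n$ has a nonempty subfamily with sum zero.
Since $b\geq nq$, we can thus choose $I_1,\dots,I_q$ with $\sum_{j\in I_a}\chi_j=0$ for all $a$.
Then $\chi$ is trivial on $H$, and its eigenspace vanishes by (\ref{eq:invariants}).

To prove (\ref{eq:invariants}), let $J$ be the complement of $I_1\cup\dots\cup I_q$.
Let $\widetilde V$ be the preimage of $V$ under
$$
Bl_0\A^{I_1}\times\dots\times Bl_0\A^{I_q}\times\A^J\to\A^b .
$$
The morphism $\widetilde V\to V$ is proper and $H$-equivariant, and each scheme point of $V$ has a preimage with the same residue field.
So it is surjective on Chow groups, and it suffices to prove (\ref{eq:invariants}) for $\widetilde V$.

There is an $H$-invariant morphism
$$
\widetilde V\to\CP^{|I_1|-1}\times\dots\times\CP^{|I_q|-1}\times\A^J .
$$
By Lemma \ref{lem:fibres}, we may replace $\widetilde V$ by its fibre $V'$ over a scheme point.
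Represent that point by vectors $(p_1,\dots,p_q,p_J)$ over its residue field.
Then
$$
V'=\{(\sigma_1,\dots,\sigma_q)\in\A^q\mid(\sigma_1p_1,\dots,\sigma_qp_q,p_J)\in V\}.
$$
Hence $V'$ is the preimage of a closed subscheme $V''\subset\A^q$ under the finite flat map $\psi:(\sigma_a)\mapsto(\sigma_a^n)$.
We have $\psi^*\psi_*=\sum_{g\in H}g_*$ on cycles on $V'$, cf.\ \cite[Example 1.7.6]{Fu}.
It is therefore enough to show $\CH_i(V'')_{(\ell)}=0$ for $i\leq c$.

In case (1), $V''$ is defined by one equation of degree at most one.
So it is empty or an affine space of dimension at least $q-1>c$, and we are done.
In case (2), $V''$ is empty or is defined by one equation of degree at most three in an affine space of dimension at least $q-1=c+1+\binom{c+3}{2}$.
Here Lemma \ref{lem:cubic} applies.
\end{proof}

\begin{proposition}\label{prop:Chow}
Let $L$ be a field extension of $\overline{k_0}$ and let $0\leq i\leq c$.
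Then $\CH_i(X_L)\simeq\Z$, generated by a linear subspace.
\end{proposition}

\begin{proof}
Let $W:=X_L\cap\{x=0\}$ and $U:=X_L\setminus W$.
We first show that $\CH_i(U)_{(\ell)}=0$ for all $i\leq c$ and all primes $\ell$.
Applying Lemma \ref{lem:fibres} (with $H$ trivial) to the projection $x:U\to\CP^{3m}$, we may replace $U$ by a fibre.
This fibre is the closed subscheme of $\A^{r+s}$ obtained from (\ref{eq:X}) by giving $x$ a fixed value in some field extension of $L$.

\textbf{Case 1.} The prime $\ell$ does not divide $d-1$.

We project further to the $z$-coordinates.
The fibres have the form $\{\sum_{j=1}^ra_jy_j^{d-1}=\alpha\}$.
Since $r=(c+2)(d-1)$, we conclude by Lemmas \ref{lem:fibres} and \ref{lem:diagonal}(1).

\textbf{Case 2.} The prime $\ell$ divides $d-1$.

Then $\ell$ does not divide $d$, so $\ell\geq 5$ and $\ell\nmid e$.
We project to $\A^{r+1}$ by means of $y_1,\dots,y_r$ and $\sum_jM_{2m+j}z_j^e$.
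By (\ref{eq:T}), the function $T$ is constant on each fibre.
As $\pi\neq 0$, the fibres thus have the form
$$
\Big\{\sum_{j=1}^sa_jz_j^e=\alpha,\quad \sum_{j=1}^sz_j^{3e}=\beta\Big\}.
$$
Since $s\geq s_0$, we conclude by Lemmas \ref{lem:fibres} and \ref{lem:diagonal}(2).

It follows that $\CH_i(U)=0$, so that $\CH_i(W)\to\CH_i(X_L)$ is surjective for $i\leq c$.
The polynomial $T$ vanishes for $x=0$.
Hence $W$ is given by $\sum_j z_j^d=0$ in the projective space with coordinates $y$ and $z$.
This is a cone with vertex $\CP^{r-1}=\{x=z=0\}$.
The complement of the vertex is a vector bundle of rank $r$ over a Fermat hypersurface, so its Chow groups vanish in dimensions less than $r$.
As $c<r$, the map $\Z\simeq\CH_i(\CP^{r-1})\to\CH_i(X_L)$ is surjective.
It is injective because it preserves degrees.
\end{proof}

\section{A confinement result}\label{sec:confinement}

In this section we construct the saturated set to which Proposition \ref{prop:degeneration} will be applied.

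Let $\kappa$ be an algebraically closed field in which $d(d-1)$ is invertible.
Choose positive real numbers $\gamma_1,\dots,\gamma_m$ which are linearly independent over $\Q$.
Let $F$ be the completion of the rational function field $\kappa(\tau_1,\dots,\tau_m)$ for the valuation $v$ which is trivial on $\kappa$ and satisfies $v(\tau_i)=\gamma_i$.
The field $F$ is henselian, with residue field $\kappa$ and value group
$$
\Gamma=\Z\gamma_1\oplus\dots\oplus\Z\gamma_m\subset\R .
$$

\begin{lemma}\label{lem:key}
Put $n:=d-1$, and let $h_0\in F$ satisfy $v(h_0)=0$.
Let $Y_1,\dots,Y_r,S$ be rational functions on $\CP^1_F$ with
\begin{align}\label{eq:key}
\tau_1Y_1^n+\dots+\tau_rY_r^n+S^2=h_0 .
\end{align}
Suppose that there is a point $p\in\CP^1(F)$ such that each $Y_i$ is regular at $p$ and satisfies $v(\tau_iY_i(p)^n)>0$.
Then every point of $\CP^1(F)$ has this property.
\end{lemma}

\begin{proof}
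Choose a coordinate $\sigma$ on $\CP^1_F$ such that $p$ is $\sigma=0$ and the point to be tested is $\sigma=\infty$.
We discard the indices $i$ with $Y_i=0$.

Extend $v$ to $\overline F$.
For $\rho\in\R$, let $v_\rho$ be the Gauss valuation on $\overline F(\sigma)$, given on polynomials by
$$
v_\rho\Big(\sum_j a_j\sigma^j\Big)=\min_j\big(v(a_j)+j\rho\big).
$$
For any nonzero rational function $Y$, the function $\rho\mapsto v_\rho(Y)$ is continuous.
If $a$ and $a'$ are the leading coefficients of the Laurent expansions of $Y$ at $0$ and $\infty$, then
\begin{align}\label{eq:ends}
v_\rho(Y)=\begin{cases}
v(a)+\rho\cdot\ord_0(Y)&\text{for }\rho\gg0,\\
v(a')-\rho\cdot\ord_\infty(Y)&\text{for }\rho\ll0.
\end{cases}
\end{align}
Put $\varphi_i(\rho):=v_\rho(\tau_iY_i^n)$.
By (\ref{eq:ends}), the hypothesis says that all $\varphi_i(\rho)$ are positive for $\rho\gg0$, and the conclusion says that they are all positive for $\rho\ll0$.
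We show that they are positive on all of $\R$.

If not, there is a largest real number $\rho_0$ with $\min_i\varphi_i(\rho_0)\leq 0$.
By continuity, this minimum is zero.
The value group of $v_{\rho_0}$ on $F(\sigma)$ is $\Gamma':=\Gamma+\Z\rho_0$, and $\Gamma'/\Gamma$ is cyclic.
If $\varphi_i(\rho_0)=0$, then
$$
\gamma_i/n=-v_{\rho_0}(Y_i)\in\Gamma'.
$$
Two different indices with this property would give a subgroup $(\Z/n)^2$ of the cyclic group $\Gamma'/\Gamma$.
So there is exactly one such index $i$.
Moreover, $\Gamma'/\Gamma$ has nonzero torsion and is therefore finite.
Hence $\rho_0=v(\alpha)$ for some $\alpha\in\overline F$.

The residue field of $v_{\rho_0}$ on $\overline F(\sigma)$ is the rational function field $\kappa(\xi)$, where $\xi$ is the class of $\sigma/\alpha$.
The element $Y:=\tau_i^{1/n}Y_i$ is a unit for $v_{\rho_0}$.
All terms $\tau_jY_j^n$ with $j\neq i$ have positive valuation, and $S$ is integral by (\ref{eq:key}).
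Reducing (\ref{eq:key}), we obtain
$$
\overline Y^n+\overline S^2=\overline{h_0}\qquad\text{in }\kappa(\xi),
$$
with $\overline{h_0}\in\kappa^*$.
This equation defines a smooth affine curve over $\kappa$ of genus $(n-1)/2>0$.
So $\overline Y$ is a constant $a\in\kappa^*$, which means $v_{\rho_0}(Y-a)>0$.
By continuity, $v_\rho(Y-a)>0$ for all $\rho$ close to $\rho_0$.
For those $\rho$ we get $\varphi_i(\rho)=n\cdot v_\rho(Y)=0$, which contradicts the maximality of $\rho_0$.
\end{proof}

From now on we put $x_0=1$.
The equations $g_1=\dots=g_{2m}=0$ then define the product $C^m\subset\A^{3m}_\kappa$, where
$$
C=\{u=t^2,\ w+w^2=tu\}\subset\A^3_\kappa .
$$
As $3$ is invertible in $\kappa$, the curve $C$ is an elliptic curve with one point removed.
By Hensel's lemma, there is a point $\eta\in C^m(F)$ with
$$
t_i=\tau_i,\qquad u_i=\tau_i^2,\qquad v(w_i)>0\qquad(1\leq i\leq m).
$$
All coordinates of $\eta$ have positive valuation, and so $v(h(\eta))=0$.

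We introduce new variables $Y_1,\dots,Y_r$, $Z_1,\dots,Z_s$ and $G_1,\dots,G_{2m}$, and put
\begin{align}\label{eq:T'}
T':=\sum_{\nu=1}^{2m}M_\nu G_\nu^2+\sum_{j=1}^sM_{2m+j}Z_j^e .
\end{align}
Fix $\overline\lambda\in\kappa^*$.
Let $U_0$ be the affine $\kappa$-scheme with coordinates $(x,Y,Z,G)$ and equations
\begin{align}\label{eq:U0}
g_1=\dots=g_{2m}=0,\qquad \sum_{i=1}^rt_iY_i^{d-1}+\overline\lambda\,T'^2=h .
\end{align}

\begin{proposition}\label{prop:saturated}
The set
$$
\Omega:=\big\{(x,Y,Z,G)\in U_0(F)\ \big|\ x=\eta\ \text{ and }\ v(\tau_iY_i^{d-1})>0\text{ for all }i\big\}
$$
is saturated in $(U_0)_F$.
It contains a point at which the Jacobian matrix of the $2m+1$ equations (\ref{eq:U0}) has rank $2m+1$.
\end{proposition}

\begin{proof}
Consider a rational map $\CP^1_F\dashrightarrow(U_0)_F$ which sends some $F$-point into $\Omega$.
Its $x$-component is a rational map to $C^m_F$, so it is constant, with value $\eta$.
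Let $p\in\CP^1(F)$ be arbitrary.
We apply Lemma \ref{lem:key} with $S=\overline\lambda^{1/2}T'$ and $h_0=h(\eta)$.
It shows that each $Y_i$ is regular at $p$, with $v(\tau_iY_i(p)^{d-1})>0$.
By (\ref{eq:U0}), the function $T'$ is then regular at $p$ as well.

Since $e$ is even, $T'$ is the value of the diagonal quadratic form
$$
\langle M_1(\eta),\dots,M_{2m+s}(\eta)\rangle
$$
on the vector $(G_1,\dots,G_{2m},Z_1^{e/2},\dots,Z_s^{e/2})$.
The coefficients of this form are distinct squarefree monomials in $\tau_1,\dots,\tau_m$.
Their valuations are thus distinct modulo $2\Gamma$, and so the form is anisotropic over $F$.
If the above vector had a pole at the $F$-point $p$, then its leading coefficient would be a nonzero isotropic vector over $F$, because $T'$ is regular at $p$.
Hence all $G_\nu$ and $Z_j$ are regular at $p$.
The map is therefore defined at $p$ and sends $p$ into $\Omega$.
This proves that $\Omega$ is saturated.

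By Hensel's lemma, there is a unit $a\in F$ with $\overline\lambda a^4=h(\eta)$.
Since $M_1=1$, the point with $x=\eta$, $G_1=a$ and all other coordinates zero lies in $\Omega$.
At this point, consider the derivatives of the equations (\ref{eq:U0}) with respect to $u_1,w_1,\dots,u_m,w_m,G_1$.
They form a triangular matrix whose diagonal entries are $1$, $1+2w_i$ and $4\overline\lambda a^3$.
None of these is zero.
\end{proof}

\begin{remark}
Over a suitable extension of $F$ of degree $d-1$, the terms $\tau_1Y_1^{d-1}$ and $\tau_2Y_2^{d-1}$ can cancel, and Lemma \ref{lem:key} fails.
Over a suitable extension of degree $2$, the quadratic form in the last proof becomes isotropic.
So the confinement disappears over extensions of coprime degrees.
This explains why zero-cycles do not detect it, in accordance with Proposition \ref{prop:Chow}.
\end{remark}

\section{Proof of main results}

\begin{theorem}\label{thm:retract}
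Let $X$ be the hypersurface (\ref{eq:X}), and let $k$ be an algebraically closed field which contains $k_0$.
Then $X_k$ is not a retract of $Y\times\A^b$ for any $b\geq0$ and any $k$-variety $Y$ with $\dim Y<m$.
In particular, $X_k$ is not retract rational, and it is not stably birational to any variety of dimension less than $m$.
\end{theorem}

\begin{proof}
A retraction as in the statement spreads out over a $\overline{k_0}$-variety.
Restricting to a general closed point gives a retraction over $\overline{k_0}$, and hence over every algebraically closed extension of $k_0$.
It is therefore enough to prove the theorem for one such extension.

Choose a complete discrete valuation ring $A$ with algebraically closed residue field $\kappa$, which dominates the $\pi$-adic valuation ring of $k_0$ and contains a $4e(d-1)$-th root of $\pi$.
We use this root to define the fractional powers of $\pi$ below.
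Let $K$ be the fraction field of $A$.
By the choices in Section \ref{sec:construction}, $d(d-1)$ is invertible in $\kappa$ and $\lambda$ has nonzero image $\overline\lambda\in\kappa$.

In the chart $x_0=1$, we substitute
\begin{align}\label{eq:substitution}
y_i=\pi^{1/(d-1)}Y_i,\qquad z_j=\pi^{1/(2e)}Z_j,\qquad g_\nu=\pi^{1/4}G_\nu .
\end{align}
Comparing (\ref{eq:T}) with (\ref{eq:T'}), we find $T=\pi^{1/2}T'$.
We also have $z_j^d=\pi^{3/2}Z_j^d$.
So the equation (\ref{eq:X}) becomes divisible by $\pi$.
Let $\mathcal U$ be the affine $A$-scheme with coordinates $(x,Y,Z,G)$ and equations
\begin{gather*}
g_\nu=\pi^{1/4}G_\nu\qquad(1\leq\nu\leq 2m),\\
\sum_{i=1}^rt_iY_i^{d-1}+\lambda T'^2=h+\pi^{3/2}\sum_{j=1}^sZ_j^d .
\end{gather*}
By (\ref{eq:substitution}), the generic fibre of $\mathcal U$ is isomorphic to $X_K\cap\{x_0\neq0\}$.
It is geometrically integral by Lemma \ref{lem:smooth}.
The special fibre of $\mathcal U$ is the scheme $U_0$ from (\ref{eq:U0}).

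Let $F$ and $\Omega$ be as in Section \ref{sec:confinement}.
By Proposition \ref{prop:saturated} and the Jacobian criterion, $\Omega$ is saturated and contains a point at which $\mathcal U$ is smooth over $A$.
Every point of $\Omega$ has $\tau_1,\dots,\tau_m$ among its coordinates, and these are algebraically independent over $\kappa$.
Proposition \ref{prop:degeneration} now gives the first assertion over $\overline K$.
The remaining assertions follow from Section \ref{subsec:retracts}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assumptions on $k$ imply that it contains a field $k_0$ as in Section \ref{sec:construction}.
As noted after (\ref{eq:ms}), we can choose $m$ and $s$ so that the hypersurface (\ref{eq:X}) has the given dimension $N$.
It is smooth by Lemma \ref{lem:smooth}.
Item (1) follows from Proposition \ref{prop:Chow}, and item (2) follows from Theorem \ref{thm:retract}.
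\end{proof}

The equation in Section \ref{subsec:equations} is the case $d=12$, $c=0$, $\pi=5$ and $\lambda=7$ of (\ref{eq:X}), for which $r=22$ and $s_0=20$.
So the claims made there hold as well.

\begin{proof}[Proof of Corollary \ref{cor:unirational}]
Take the hypersurface from Section \ref{subsec:equations}.
Its dimension satisfies $N\leq 3m+43\leq 5m$, because $m\geq 22$.
By Theorem \ref{thm:retract}, it is not stably birational to any variety of dimension less than $N/5$.
It has an integral decomposition of the diagonal by Proposition \ref{prop:Chow}.
Finally, every smooth complex hypersurface of degree $12$ and sufficiently large dimension is unirational by \cite{HMP}.
\end{proof}

\end{document}
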